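\documentclass{amsproc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
 \newtheorem{thm}{Theorem}
 \newtheorem{prop}{Proposition}
 \newtheorem{lem}{Lemma}
 \newtheorem{cor}{Corollary}
\theoremstyle{definition}
 \newtheorem{dfn}{Definition}
 \newtheorem{rem}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}

\title{Connectedness and Barth--Lefschetz theorems over homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Mathematics Subject Classification (2020): 14M15, 14F45, 14M07}

\begin{document}
\begin{abstract}
We prove a Fulton--Hansen connectedness theorem for every rational homogeneous space. Its hypothesis is numerical, and it is optimal for Grassmannians. We also prove Barth--Lefschetz theorems for subvarieties with positive Schubert coefficients, including the full Barth--Larsen theorem on products of projective spaces.
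\end{abstract}
\maketitle

\section{Introduction}

Let $Y=G/P$ be a complex rational homogeneous space of dimension $n$, with $G$ semisimple and simply connected. Given a morphism $f=(f_1,f_2):X\to Y\times Y$ from an irreducible variety, put
\[
F_g:=\{x\in X\mid f_2(x)=g f_1(x)\},\qquad g\in G.
\]
Thus $F_1$ is the inverse image of the diagonal. For $Y=\PP^n$ and $X$ complete, Fulton and Hansen \cite{FH} proved that $F_1$ is connected if $\dim f(X)>n$. This underlies the Gaffney--Lazarsfeld theorem on the ramification of coverings \cite{GL}. The statement already fails for Grassmannians, and Fulton and Lazarsfeld \cite{FL} suggested that the right hypothesis is numerical.

We give such a hypothesis for every $Y$. Let $Y_w$ and $Y^w$, for $w\in W/W_P$, be the Schubert varieties of dimension $\ell(w)$ and of codimension $\ell(w)$. Say that $f$ \emph{meets} $(u,v)$ if $[\overline{f(X)}]\cdot[Y_u\times Y^v]\neq0$. The graph $\Gamma(f)$ has a vertex $w$ whenever $f$ meets $(w,w)$. It has an edge $\{u,v\}$ whenever $v$ covers $u$ in the Bruhat order and $f$ meets $(u,v)$. A connected component of $\Gamma(f)$ \emph{touches} a simple reflection $s$ if it contains a vertex fixed by $s$, or an edge of the form $\{sw,w\}$.

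\begin{thm}\label{thm1}
Suppose that $\Gamma(f)$ is nonempty and that each of its components touches every simple reflection.
\begin{enumerate}
\item[(a)] For general $g$, the set $F_g$ is irreducible.
\item[(b)] If $X$ is complete, then $F_g$ is nonempty and connected for every $g$.
\item[(c)] If $X$ is complete and normal, then $\pi_1(F_g)\to\pi_1(X)$ is surjective for every $g$.
\end{enumerate}
\end{thm}

On $\PP^n$ the hypothesis says exactly that $\dim f(X)>n$. On a Grassmannian it cannot be weakened (Proposition \ref{optimal}).

Our other results concern subvarieties of small codimension. Following Debarre \cite{Deb}, an irreducible subvariety $X\subset Y$ of codimension $c$ is \emph{bulky} if it meets every subvariety of dimension $c$. Equivalently, all the Schubert coefficients of $[X]$ are positive. On $\PP^n$ this is automatic.

\begin{thm}\label{thm2}
Let $Y$ be a product of projective spaces, and let $X\subset Y$ be a local complete intersection of pure codimension $c$ with at least one bulky component. Then
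\[
\pi_i(Y,X)=0\qquad\text{for } i\le n-2c+1.
\]
\end{thm}

For one factor this is the theorem of Barth and Larsen \cite{Bar,Lar}, in the form given in \cite[\S9]{FL}.

Call $\xi\in H^{2c}(Y,\QQ)$ a \emph{Lefschetz class} if cup product with $\xi$ is injective on the intersection cohomology $IH^i(Y_w,\QQ)$ for all $w$ and all $i\le\ell(w)-c$. This is a Zariski open condition. By the hard Lefschetz theorem, it holds for nonzero multiples of the $c$-th power of an ample class.

\begin{thm}\label{thm3}
Let $Y=G/P$ be arbitrary, let $X\subset Y$ be a smooth bulky subvariety of codimension $c$, and put $e=n-2c$.
\begin{enumerate}
\item[(a)] If $e\ge2$, or if $e=1$ and $G$ is simply laced, then $\pi_i(Y,X)=0$ for $i\le2$.
\item[(b)] $H^{p,q}(X)=0$ for $p\neq q$ and $p+q\le e$.
\item[(c)] If $e\geq3$, then $\mathrm{Pic}(Y)\to\mathrm{Pic}(X)$ is an isomorphism.
\item[(d)] If $[X]$ is a Lefschetz class, then $H^k(Y,\QQ)\to H^k(X,\QQ)$ is an isomorphism for $k<e$.
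\end{enumerate}
\end{thm}

The bounds in (c) and (d) are sharp. The Segre variety $\PP^1\times\PP^3$ lies in a smooth quadric of dimension $6$ (compare \cite{AC}). Its class is a multiple of the square of the hyperplane class, it has $e=2$, and its Picard number is two. We do not know whether (d) holds for every bulky class, or with integer coefficients.

Earlier theorems valid on every $G/P$ were mostly expressed through the coampleness $\mathrm{ca}(Y)$. Faltings \cite{Fal} proved connectedness when $\mathrm{codim}\,f(X)<\mathrm{ca}(Y)$; see also \cite{Han}. Sommese and Van de Ven \cite{SV} proved that $\pi_i(Y,X)=0$ for smooth $X$ and $i\le \mathrm{ca}(Y)-2c+1$. For the Grassmannian $G(k,2k)$ one has $n=k^2$, while $\mathrm{ca}(Y)=2k-1$.

Numerical connectedness theorems were proved by Debarre \cite{Deb} for products of projective spaces and Grassmannians, and by Perrin \cite{Per} for isotropic Grassmannians. Their criteria for the diagonal rest on Deligne's reduction to a Bertini theorem, which has not been extended to exceptional groups. On $G(k,2k)$, Debarre's criterion for simple connectedness requires $e\geq k$, whereas Theorem \ref{thm3}(a) requires $e\geq1$.

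Arrondo and Caravantes \cite{AC} determined the Picard group, for $e\geq2$, in Grassmannians of lines and in $\PP^a\times\PP^a$. Perrin \cite{Per} treated further spaces, using definiteness of certain intersection forms. Laterveer \cite{Lat} proved that $H^1(X,\QQ)=0$ for $e\geq1$. He also proved the case $q=0$ of (b), assuming a standard conjecture when $c>2$.

Part of Barth's range can be reached from Sommese's work. If the normal bundle $N$ of a smooth bulky $X$ had a trivial quotient on a subvariety of dimension $c$, then $c_c(N)=[X]|_X$ would vanish on that subvariety. So $N$ is $(c-1)$-ample, and \cite{Som} gives $\pi_i(Y,X)=0$ for $i\le n-3c+2$. This falls short of Barth's range by $c-1$, and it says nothing when $3c>n+1$.

For coverings of spaces of Picard number one, Tu \cite{Tu} extended the Gaffney--Lazarsfeld theorem, and the ampleness of the associated vector bundle was proved recently in \cite{Amp}. Tu observed that the known connectedness theorems for the diagonal were too weak for his purpose, and relied on a theorem of Koll\'ar \cite{Kol} instead. Theorem \ref{thm1} contains the statement that he needs (Corollary \ref{cover}).

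To prove Theorem \ref{thm1}, we regard the components of $F_g$ as a finite covering of $G$. We follow a branch divisor to infinity, where the diagonal degenerates to $\bigcup Y_w\times Y^w$ as in \cite{BP,BL}. The divisor must meet the lines attached to some simple reflection, and the hypothesis shows that the covering is unramified along those lines. The other proofs start from Barth's idea of comparing $X$ with a nearby translate. We then magnify the translate until it looks like an affine space.

\section{Preliminaries}

We work over $\CC$. Cohomology has rational coefficients unless others are shown. We use Kleiman's theorem on general translates \cite{Kle} and Thom's first isotopy lemma \cite[Part I]{GM} freely.

Fix opposite Borel subgroups $B\subset P$ and $B^-$, with unipotent radicals $U,U^-$ and common torus $T$. Identify $W/W_P$ with the set of $T$-fixed points of $Y$. The cells $C_w=Bw$ and $C^w=B^-w$ have closures $Y_w$ and $Y^w$. A morphism $f$ meets $(u,v)$ exactly when $f(X)$ meets a general translate of $Y_u\times Y^v$.

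Let $P_s\supset B$ be the minimal parabolic subgroup of a simple reflection $s$. If $sv\le v$, then $Y_v$ is $P_s$-stable, with open orbit $P_sv=C_v\cup C_{sv}$. If $sv<v$, there is a $P_s$-equivariant map $P_sv\to P_s/B=\PP^1$ whose fiber over the base point is $C_{sv}$.

Let $\tau:\CC^*\to T$ be a regular dominant cocharacter. The point $w$ has an open neighborhood that is isomorphic to a $T$-module $C_w\times C^w$. The weights of $\tau$ are positive on the first factor and negative on the second.

\begin{thm}[{\cite[\S3]{BL}}]\label{degen}
Let $\cY\subset Y\times Y\times\mathbb A^1$ be the closure of $\{(y,\tau(t)y,t)\mid t\neq0\}$. Its scheme-theoretic fiber over $0$ is the reduced union
\[
\cY_0=\bigcup_wY_w\times Y^w.
\]
\end{thm}

\begin{rem}\label{rem1}
We need three further properties of this family.

(1) Since $\cY_0$ is reduced and the other fibers are smooth, $\cY$ is normal. The Milnor fibers of $t$ are connected, for otherwise $t$ would locally have a nontrivial root.

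(2) The map $\cY\to\mathbb A^1$ is smooth along $C_w\times C^w\subset\cY_0$. Indeed, in the above chart $\cY$ is parametrized by
$(a,b,t)\mapsto((a,\tau(t)^{-1}b),(\tau(t)a,b),t)$.

(3) An element $u\in U$ acts on $\cY$ by $(u,\tau(t)u\tau(t)^{-1})$, and an element $u\in U^-$ acts by $(\tau(t)^{-1}u\tau(t),u)$. At $t=0$ these become $(u,1)$ and $(1,u)$. So the nearby cycles of $\cY\to\mathbb A^1$ are locally constant on each cell $C_u\times C^v$ of $\cY_0$.
\end{rem}

We also use the following two results.

\begin{thm}[{\cite[Part II, \S1.2]{GM}}]\label{lef}
Let $M\subset\PP^n$ be a locally closed local complete intersection of pure dimension $m$ that is a union of strata of an algebraic Whitney stratification of $\PP^n$. If a linear subspace $L$ of codimension $c$ is transversal to all strata, then the pair $(M,M\cap L)$ is $(m-c)$-connected.
\end{thm}

This is usually stated for general $L$. The transversal subspaces form a connected family, over which the pair is topologically locally trivial.

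\begin{thm}[{\cite[Lemma 1.5]{Nor}}]\label{nori}
Let $\pi:M\to N$ be a dominant morphism of smooth connected varieties with connected general fiber $F$. Suppose that, outside a subset of codimension two in $N$, every fiber contains a point where $\pi$ is smooth. Then $\pi_1(F)\to\pi_1(M)\to\pi_1(N)$ is exact.
\end{thm}

The next lemma is essentially Barth's observation.

\begin{lem}\label{barth}
Let $X\subset Y$ be a closed algebraic subset and let $g\in G$ be general. Then the inclusion $(gX,gX\cap X)\to(Y,X)$ is homotopic, as a map of pairs, to a map with image in $X$. Moreover, the maps $x\mapsto x$ and $x\mapsto gx$ from $X\cap g^{-1}X$ to $X$ are homotopic.
\end{lem}

\begin{proof}
Choose a neighborhood that deformation retracts onto $X$. If $g$ is close to $1$, this neighborhood contains all the translates of $X$ along a short path from $1$ to $g$. Both assertions follow for such $g$. The pairs $(X,X\cap g^{-1}X)$ form a topologically locally trivial family over a dense Zariski open subset of $G$. That subset is connected and contains elements close to $1$, so the assertions hold throughout it.
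\end{proof}

\begin{dfn}
A locally closed complex submanifold $\Lambda\subset Y$ is a \emph{limit} of $X$ if its inclusion extends to a holomorphic map $\iota$ from a neighborhood of $\Lambda\times\{0\}$ in $\Lambda\times\CC$ to $Y$, such that $\iota(\cdot,t)$ takes values in a translate of $X$ for each $t\neq0$.
\end{dfn}

Every translate of a limit is again a limit.

\begin{lem}\label{limit}
Let $\Lambda$ be a contractible limit of $X$ that is transversal to a Whitney stratification of $X$ near $\Lambda$. Then the maps $H_i(\Lambda,\Lambda\cap X;\ZZ)\to H_i(Y,X;\ZZ)$ are zero. The inclusion $\Lambda\cap X\to X$ kills all homology classes of positive degree and all loops.
\end{lem}

\begin{proof}
Let $K\subset\Lambda$ be compact. For $(g,t)$ close to $(1,0)$, the maps $g\iota(\cdot,t)$ are transversal to the strata near $K$. By the isotopy lemma, the inclusion $(K,K\cap X)\to(Y,X)$ is homotopic to a map of pairs whose image lies in that of $g\iota(\cdot,t)$. Take $t\neq0$ and then take $g$ general. The image now lies in a general translate of $X$, and Lemma \ref{barth} deforms the map into $X$. This proves the first assertion. It also proves the second, since a loop or a cycle of positive degree in $\Lambda\cap X$ bounds in some $K$.
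\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $X$ is smooth and projective. To see this, take a smooth projective model $\tilde X$ on which $f$ is defined, mapping onto $X$ if $X$ is complete. The graph does not change. For general $g$, a common dense open subset of $X$ and $\tilde X$ is dense in both versions of $F_g$. If $X$ is complete and normal, then $\pi_1(\tilde X)\to\pi_1(X)$ is surjective.

The variety $\cI=\{(x,g)\mid x\in F_g\}$ is a bundle over $X$ with fiber $P$. It is therefore smooth and irreducible. The projection $\pi:\cI\to G$ is proper, with fibers $F_g$.

Given $\tau$, put $S=G\times G\times\mathbb A^1$ and
\begin{equation}\label{J}
\cJ=\{(x,h_1,h_2,t)\in X\times S\mid (h_1^{-1}f_1(x),h_2^{-1}f_2(x),t)\in\cY\}.
\end{equation}
This is a bundle over $X\times\cY$ with fiber $P\times P$, so it is normal and irreducible. It is proper over $S$. Over $t\neq0$ it is the pullback of $\cI$ by the smooth map
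\[
(h_1,h_2,t)\mapsto h_2\tau(t)h_1^{-1}.
\]
Over $t=0$ it is the union of the irreducible varieties $\cJ_w$ lying above $Y_w\times Y^w$. The fiber of $\cJ_w$ over $(h_1,h_2)$ is $f^{-1}(h_1Y_w\times h_2Y^w)$. Hence $\cJ_w$ dominates $G\times G$ exactly when $w$ is a vertex of $\Gamma(f)$.

\medskip
$(*)$ \emph{If $f(x)\in h_1C_w\times h_2C^w$, and $f$ is transversal to this cell at $x$, then $\cJ\to S$ is smooth at $(x,h_1,h_2,0)$.}
\medskip

Indeed, by Remark \ref{rem1}(2), $\cJ$ is smooth at this point, and the fiber is smooth of the expected dimension $\dim X-n$. Since $\Gamma(f)$ is nonempty, such points exist. So $\cJ\to S$ and $\pi$ are surjective. Let
\[
\cI\to G'\to G,\qquad \cJ\to S'\to S
\]
be the Stein factorizations. The varieties $G'$ and $S'$ are normal, and over $t\neq0$ the second is the pullback of the first.

If $\cJ\to S$ is smooth at some point above $z\in S'$, then $S'\to S$ has a local analytic section through $z$. As $S'$ is analytically irreducible at $z$, the map $S'\to S$ is a local isomorphism there. The same remark applies to $G'\to G$.

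\begin{prop}\label{key}
Above every prime divisor $D'\subset G'$ there is a point of $\cI$ at which $\pi$ is smooth.
\end{prop}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: a point of $D'$ at infinity.} Since $\mathrm{Pic}(G)=0$, the image $D\subset G$ of $D'$ has an equation $\delta$. Write
\[
\delta(g)=\sum_\lambda\mathrm{tr}(A_\lambda g),\qquad 0\neq A_\lambda\in\mathrm{End}(V_\lambda),
\]
with finitely many distinct irreducible representations $V_\lambda$, not all trivial. Choose $\tau$ so that their lowest weights take distinct values on $\tau$. Let $V_\lambda$ give the smallest value $a$. Then $a<0$, and
\[
\delta(h_2\tau(t)h_1^{-1})=t^a\bigl(\langle h_1\phi,A_\lambda h_2\xi\rangle+O(t)\bigr),
\]
where $\xi\in V_\lambda$ is a lowest weight vector and $\phi\in V_\lambda^*$ is a highest weight vector. The leading coefficient is not identically zero. Its zeros are therefore the points with $t=0$ of the closure $\bar D\subset S$ of the inverse image of $D$.

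Choose a simple reflection $s$ such that $P_s$ moves the line $\CC\phi$. Fix a general pair $(h_1,h_2)$. The projective curve $P_s[\phi]$ meets every hyperplane, so $(h_1p,h_2,0)\in\bar D$ for some $p\in P_s$. Since $S'\to S$ is finite, the closure $\bar D'\subset S'$ of the inverse image of $D'$ contains a point $z$ above $(h_1p,h_2,0)$.

\emph{Step 2: the choice of a vertex.} Let $S'_0$ be an irreducible component of $\{t=0\}\subset S'$ through $z$. It maps onto $G\times G$. It is therefore the image of $\cJ_w$ for some vertex $w$.

If $\{u,v\}$ is an edge, then $\cJ_u\cap\cJ_v$ dominates $G\times G$. Its image in $S'$ then contains a component of $\{t=0\}$, so $\cJ_u$ and $\cJ_v$ have the same image. Thus every vertex $v$ in the component of $w$ satisfies $\cJ_v\twoheadrightarrow S_0'$. By hypothesis we can choose $v$ so that either $sv=v$, or $sv<v$ and $\{sv,v\}$ is an edge.

Since $pY_v=Y_v$, the fiber of $\cJ_v$ over $(h_1p,h_2)$ is
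\[
E=f^{-1}(h_1Y_v\times h_2Y^v).
\]
It maps to a finite subset of $S'$ containing $z$. So some irreducible component $K$ of $E$ maps to $z$.

\emph{Step 3: a transversal point of $K$.} Put $O=P_sv$. Because $(h_1,h_2)$ is general, $f$ is transversal to $h_1O\times h_2C^v$, and the inverse image of this set meets $K$ in a dense open subset $K^0$. We claim that some $x\in K^0$ has $f_1(x)\in h_1pC_v$.

If $sv=v$, then $pC_v=O$ and the claim is clear. Otherwise $O\setminus pC_v$ is one fiber of $\rho:O\to\PP^1$. It suffices to show that $x\mapsto\rho(h_1^{-1}f_1(x))$ is not constant on $K^0$. The variety
\[
\mathcal E=\{(x,g_1,g_2)\mid f(x)\in g_1O\times g_2C^v\}
\]
is smooth and irreducible. It maps to $G\times G\times\PP^1$ by $(g_1,g_2,\rho(g_1^{-1}f_1(x)))$. This map is $P_s$-equivariant, and it is dominant because $f$ meets $(sv,v)$. It is thus a submersion on a dense open subset of $\mathcal E$. That subset meets every component of a general fiber of $\mathcal E\to G\times G$. Hence $K^0$ dominates $\PP^1$, which proves the claim.

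As $pC_v$ is open in $O$, we may apply $(*)$. The map $\cJ\to S$ is smooth at $(x,h_1p,h_2,0)$, a point above $z$. So $S'\to S$ is a local isomorphism at $z$, and $\cJ\to S'$ is open near this point. The points of $\bar D'$ near $z$ with $t\neq0$ therefore lift to points where $\cJ\to S$ is smooth. Their images in $\cI$ have the required property.
\end{proof}

By the proposition, $G'\to G$ is \'etale in codimension one. By purity of the branch locus it is \'etale, and $G'=G$ because $G$ is simply connected. So every $F_g$ is connected. The general one is also smooth, hence irreducible. This proves (a) and (b).

The proposition also verifies the hypothesis of Theorem \ref{nori}. Hence
\begin{equation}\label{pione}
\pi_1(F_g)\to\pi_1(\cI)\quad\text{is surjective}
\end{equation}
for general $g$. Any fiber of $\pi$ is a deformation retract of a neighborhood that contains general fibers, so \eqref{pione} holds for all $g$. Since $P$ is connected, $\pi_1(\cI)\to\pi_1(X)$ is surjective, and (c) follows.
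\end{proof}

We record two consequences. The first is the form of Koll\'ar's theorem used in \cite{Tu}.

\begin{cor}\label{cover}
Let $Y$ have Picard number one. Let $X_1\to Y$ be surjective and $X_2\to Y$ nonconstant, with $X_1,X_2$ complete and irreducible. Then $X_1\times_YX_2$ is connected.
\end{cor}

\begin{proof}
The graph is the Hasse diagram of a lower ideal containing the base point $o$ and the unique element $s_0o$ of length one. It is connected, and every simple reflection other than $s_0$ fixes $o$.
\end{proof}

\begin{cor}\label{bulky}
Let $X_1,X_2$ be complete irreducible varieties mapping to $Y$, with bulky images of codimensions $c_1,c_2$. Put $e=n-c_1-c_2$. Suppose that $e\geq2$, or that $e=1$ and $G$ is simply laced. Then Theorem \ref{thm1} applies to $X_1\times X_2\to Y\times Y$. In particular, $X_1\times_YX_2$ is connected.
\end{cor}

\begin{proof}
The graph is the Hasse diagram of $\{w\mid c_1\le\ell(w)\le c_1+e\}$. Each component contains vertices of all these lengths. Fix a component and a simple reflection $s$. If $e\geq2$, take a vertex $w$ of length $c_1+1$. Either $sw=w$, or $\{sw,w\}$ is an edge.

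If $e=1$, take a vertex $u$ of length $c_1$ and a simple reflection $s'$ with $s'u>u$. We are done if $su\geq u$ or $ss'u\le s'u$. Otherwise
\[
su<u<s'u<ss'u.
\]
As $G$ is simply laced, $\langle s,s'\rangle$ then has order six and acts freely on this orbit, whose least element is $y=su$. Now $s'u$ covers $s'y$, and $\{s'y,ss'y\}$ is an edge of the same component.
\end{proof}

The next result shows in what sense Theorem \ref{thm1} is optimal.

\begin{prop}\label{optimal}
Let $X$ be smooth, projective and irreducible.
\begin{enumerate}
\item[(a)] If $\Gamma(f)$ is disconnected, then so is the general $F_g$.
\item[(b)] Let $Y$ be a Grassmannian. Suppose that $\Gamma(f)$ is connected and fails to touch some simple reflection. Then there is a morphism $f':X'\to Y\times Y$ from a smooth projective irreducible variety, with $\Gamma(f')\supset\Gamma(f)$, for which the general $F_g$ is disconnected.
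\end{enumerate}
\end{prop}

\begin{proof}
(a) Consider the fiber of $\cJ$ over a general point $(h_1,h_2,0)$. If its pieces indexed by $w$ and $w'$ intersect, then $f$ meets some $(a,b)$ with $a\le w,w'\le b$. The Hasse diagram of $[a,b]$ then lies in $\Gamma(f)$, so $w$ and $w'$ are in the same component. Hence the fiber is disconnected. By $(*)$, every piece is approached by the nearby fibers. By properness these are disconnected too.

(b) Let $Y=G(k,N)$. The vertices are subsets $w=\{w_1<\dots<w_k\}$ of $\{1,\dots,N\}$, and an edge moves one element by one step. Suppose that $(i,i+1)$ is not touched. Then each vertex contains exactly one of $i$ and $i+1$. By connectedness, this element and its position $j$ are the same for all vertices. After exchanging the two factors of $Y\times Y$ if necessary, we may assume that the element is $i$.

Then $\Gamma(f)$ lies in the interval $[u,v]$ of those $w$ with $w_j=i$ and $i+1\notin w$. We have
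\begin{align*}
Y^u&=\{L\mid \dim(L\cap A)\geq k-j+1,\ \dim(L\cap A')\geq k-j\},\\
Y_v&=\{L\mid\dim(L\cap A'')\geq j\},
\end{align*}
where $A'\subset A$ and $A''$ have dimensions $N-i-1$, $N-i+1$ and $i$. Sending $L$ to the image of $L\cap A$ defines a dominant map $\psi:C^u\to\PP(A/A')=\PP^1$.

Let $g$ be general, and let $L\in C^u\cap g^{-1}Y_v$. By a dimension count, $L$ contains the line $A\cap g^{-1}A''$, which is not in $A'$. So $\psi$ is constant on this intersection. Let $X_1$ be a smooth projective model of the pullback by $\psi$ of a general double cover of $\PP^1$, and let $X_2$ be a resolution of $Y_v$. The graph of $X'=X_1\times X_2$ is the Hasse diagram of $[u,v]$. Its general $F_g$ is smooth and reducible.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $Y=\prod_{j=1}^r\PP^{a_j}$ and $e=n-2c$. We may assume that $c\geq1$ and $e\geq-1$. Let $H_j\subset Y$ be the pullback of a general hyperplane of the $j$-th factor. Put
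\[
Y(j)=Y\setminus(H_1\cup\dots\cup H_j).
\]
Thus $Y(0)=Y$, and $A=Y(r)$ is an affine space $V_1\times\dots\times V_r$. We prove by induction on $e$ that
\begin{equation}\label{vanish}
H_i(Y(j),X\cap Y(j);\ZZ)=0\qquad\text{for } i\le e+1\text{ and all } j.
\end{equation}
For $e=-1$ this says that $X\cap Y(j)$ is nonempty. So let $e\geq0$, and let $X_0$ be a bulky component of $X$.

\emph{Step 1: reduction to the affine space.} The pair $(H_j,X\cap H_j)$ satisfies the hypothesis of the theorem, with $e-1$ in place of $e$. Indeed, the incidence variety between points of $X_0$ and hyperplanes of $\PP^{a_j}$ is irreducible. So the components of $X_0\cap H_j$ all have the same class, and each of them is bulky in $H_j$.

Since $H_j$ is transversal to a Whitney stratification of $X$, it has a tubular neighborhood compatible with $X$. Put $H_j^0=H_j\cap Y(j-1)$. With integer coefficients, there is a Gysin sequence
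\begin{multline*}
H_{i-1}(H_j^0,X\cap H_j^0)\to H_i(Y(j),X\cap Y(j))\\
\to H_i(Y(j-1),X\cap Y(j-1))\to H_{i-2}(H_j^0,X\cap H_j^0).
\end{multline*}
By induction the outer terms vanish for $i\le e+1$. So in this range the inclusions identify all the groups in \eqref{vanish}. It remains to show that
\begin{equation}\label{zero}
H_i(A,X\cap A;\ZZ)\to H_i(Y,X;\ZZ)\quad\text{is zero for } i\le e+1.
\end{equation}

\emph{Step 2: a tangent space.} Let $x_0\in A$ be a general point of $X_0$, with its reduced structure. Let $\Theta\subset V=\bigoplus V_j$ be its tangent space. Dilations of $A$ with center $x_0$ extend to automorphisms of $Y$, and they show that $x_0+\Theta$ is a limit of $X$.

For $I\subset\{1,\dots,r\}$ put $V_I=\bigoplus_{j\in I}V_j$. The projection of $X_0$ to $\prod_{j\notin I}\PP^{a_j}$ is surjective or generically finite. Otherwise, if the image has dimension $d$, a general complete intersection of codimension $d+1$ misses it. The inverse image of that complete intersection has dimension at least $c$ and misses $X_0$, a contradiction. Therefore, for every $I$,
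\begin{equation}\label{generic}
\Theta+V_I=V\qquad\text{or}\qquad\Theta\cap V_I=0.
\end{equation}

Now compactify $A$ to a single projective space $\PP^n$. The group $\prod\mathrm{Aff}(V_j)$ acts on both $Y$ and $\PP^n$. Its orbits on $\PP^n$ are $A$ and one open subset of $\PP(V_I)$ for each nonempty $I$. By \eqref{generic}, the closure of $x_0+\Theta$ is transversal to every orbit.

Choose a Whitney stratification of $\PP^n$ in which $X\cap A$ and the orbits are unions of strata. Apply Kleiman's theorem within each orbit. It shows that a general translate $\Lambda$ of $x_0+\Theta$ under $\prod\mathrm{Aff}(V_j)$ has closure transversal to all strata. By Theorem \ref{lef}, the pair $(X\cap A,X\cap\Lambda)$ is $e$-connected. Since $\Lambda$ and $A$ are contractible,
\[
H_i(\Lambda,X\cap\Lambda;\ZZ)\to H_i(A,X\cap A;\ZZ)
\]
is surjective for $i\le e+1$. Lemma \ref{limit} now gives \eqref{zero}, and hence \eqref{vanish}.

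\emph{Step 3: homotopy groups.} By \eqref{vanish}, $X$ is connected, which settles the case $e=0$. Let $e\geq1$. The tubular neighborhoods of Step 1 have two-dimensional discs as fibers, so the pair $(X,X\cap A)$ is $1$-connected. Hence $\pi_1(X\cap\Lambda)\to\pi_1(X)$ is surjective. It is also trivial, by Lemma \ref{limit}. So $X$ is simply connected, and the relative Hurewicz theorem finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

In this section $X\subset Y$ is smooth and bulky, of codimension $c\geq1$ and dimension $m=c+e$. We replace $X$ by a general translate.

For $\ell(w)=m$, let $\tilde Y_w\to Y_w$ be a Bott--Samelson resolution. It is $B$-equivariant and is an isomorphism over $C_w$. The complement of $C_w$ is a simple normal crossings divisor whose components $E_i$ are towers of $\PP^1$-bundles. The fiber product $\tilde X_w=X\times_Y\tilde Y_w$ is smooth.

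\begin{lem}\label{detect}
Let $k\le e$. A class $\alpha\in H^k(X)$ that vanishes on $\tilde X_w$ for all $w$ of length $m$ is zero.
\end{lem}

\begin{proof}
We have $\alpha\cdot[Y_w]=0$ for all these $w$. Hence $\alpha\cdot\eta^c=0$ for an ample class $\eta$ on $Y$. As $k\le m-c$, the hard Lefschetz theorem gives $\alpha=0$.
\end{proof}

\begin{prop}\label{local}
Let $k>0$ and $\ell(w)=m$. The image of $H^k(X)$ in $H^k(\tilde X_w)$ is contained in
\[
\sum_{j\le k-2}H^j(X)\cdot H^{k-j}(\tilde Y_w).
\]
\end{prop}

\begin{proof}
Since $X$ is bulky, it meets $C^w$ transversally at some point. Near that point, in the chart $C_w\times C^w$, it is the graph of a function $b=\beta(a)$. The map
\[
\iota(a,t)=(a,\tau(t)^{-1}\beta(\tau(t)a))
\]
takes values in $\tau(t)^{-1}X$, and it shows that $C_w$ is a limit of $X$. By Lemma \ref{limit}, every $\alpha\in H^k(X)$ vanishes on $X\cap C_w$. By \cite[III, 8.2.8]{Del}, its restriction to $\tilde X_w$ is a sum of Gysin images of classes $\gamma_i\in H^{k-2}(X\times_YE_i)$.

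These varieties are the general fibers of the maps
\[
X\times_Y\mathcal E_i\to G/B,\qquad \mathcal E_i=G\times^BE_i,
\]
and likewise for $\tilde X_w$. The monodromy is semisimple \cite[II, 4.2.6]{Del}, and it fixes $\alpha$. So we may take the $\gamma_i$ invariant. They then extend to the smooth projective varieties $X\times_Y\mathcal E_i$ \cite[II, 4.1.1]{Del}.

The map $\mathcal E_i\to Y$ is smooth and projective, with simply connected base. So the Leray--Hirsch theorem applies to it and to its restriction over $X$. The cohomology of $X\times_Y\mathcal E_i$ is therefore generated by $H^*(X)$ and $H^*(\mathcal E_i)$. Hence $\gamma_i$ is a sum of products of classes from $H^{\le k-2}(X)$ and from $H^*(E_i)$. The projection formula gives the result.
\end{proof}

Let $Z=\bigcup_{\ell(w)\le m}C_w$, and let $\mathcal N$ be the extension by zero of the constant sheaf on $Y\setminus Z$. The inclusion of a cell is affine, so the extension by zero of $\QQ_{C_w}[\ell(w)]$ is perverse \cite[4.1.3]{BBD}. Filtering by cells gives
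\begin{equation}\label{depth}
\mathcal N\in{}^pD^{\geq m+1}(Y).
\end{equation}
In particular $\QQ_Z[m]$ is perverse.

\begin{proof}[Proof of Theorem \ref{thm3}]
We treat (a), (b) and (d) first.

(a) By Corollary \ref{bulky}, we may apply \eqref{pione} to the inclusion of $X\times X$, with $g=1$. The diagonal map $\pi_1(X)\to\pi_1(X\times X)$ is then surjective, so $\pi_1(X)=1$. Applying \eqref{pione} again gives $\pi_1(\cI)=1$.

The boundary map of the fibration $P\to\cI\to X\times X$ is, up to sign, the difference of the two maps $\pi_2(X)\to\pi_2(Y)\cong\pi_1(P)$. So $\pi_2(X)\to\pi_2(Y)$ is surjective, which proves (a).

(b) We use induction on $k=p+q\le e$. The cohomology of $\tilde Y_w$ is algebraic. By Proposition \ref{local} and induction, the image of $H^k(X)$ in $H^k(\tilde X_w)$ has only Hodge type $(k/2,k/2)$. So $H^{p,q}(X)$ maps to zero when $p\neq q$, and Lemma \ref{detect} applies.

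(d) If a class in $IH^*(Y_u)$ restricts to zero over $X$, then its product with $[X]$ is zero. So the hypothesis implies that restriction over $X$ is injective on $IH^i(Y_u)$ for $i\le\ell(u)-c$. Taking $Y_u=Y$ proves injectivity in (d).

We prove surjectivity by induction on $k<e$, the case $k=0$ being clear. Let $\alpha\in H^k(X)$. By Proposition \ref{local} and induction, $\alpha|_{\tilde X_w}$ comes from $H^k(\tilde Y_w)$. Write $IC_w$ for the perverse intersection complex of $Y_w$. By the decomposition theorem, $IC_w[-m]$ is a direct summand of the direct image of $\QQ_{\tilde Y_w}$, compatibly with the maps from the constant sheaf. So the image of $\alpha$ in $H^{k-m}(X,IC_w)$ is the restriction of a class $\alpha_w\in IH^k(Y_w)$. We must glue the $\alpha_w$.

The perverse sheaf $\QQ_Z[m]$ underlies a mixed Hodge module of weights at most $m$. Its top graded piece is $\mathrm{gr}_m=\bigoplus_{\ell(w)=m}IC_w$ \cite[\S4.5]{Sai}. The next piece $\mathrm{gr}_{m-1}$ is semisimple and constant on cells, so it is a sum of complexes $IC_u$. Consider the boundary map
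\[
d:H^{k-m}(Y,\mathrm{gr}_m)\to H^{k-m+1}(Y,\mathrm{gr}_{m-1}).
\]
The restriction of $(\alpha_w)$ over $X$ comes from $H^{k-m}(X,\QQ_Z[m])$. Hence $d(\alpha_w)$ restricts to zero over $X$. Its components lie in groups $IH^i(Y_u)$ with
\[
i=k-m+1+\ell(u)\le\ell(u)-c,
\]
because $k<e$. Therefore $d(\alpha_w)=0$.

The source of $d$ is pure of weight $k$, while $H^{k-m+1}(Y,W_{m-2})$ has weights less than $k$. By strictness, the boundary of $(\alpha_w)$ in $H^{k-m+1}(Y,W_{m-1})$ also vanishes. So $(\alpha_w)$ comes from $H^k(Z)$. As $Z$ is a union of cells, it comes from some $\lambda\in H^k(Y)$. Then $\alpha-\lambda$ vanishes on every $\tilde X_w$, and Lemma \ref{detect} gives $\alpha=\lambda|_X$.

(c) By (a), the map $H^2(Y,\ZZ)\to H^2(X,\ZZ)$ is split injective, the target is torsion free, and $\mathrm{Pic}(X)$ injects into it. Since $\mathrm{Pic}(Y)=H^2(Y,\ZZ)$, it suffices to show that every $\alpha\in H^2(X,\QQ)$ comes from $Y$. Put
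\[
Y'=\bigcup_{\ell(u)\geq c}C_u,\qquad Y''=\bigcup_{\ell(v)\le m}C^v,\qquad \cY_0^\circ=\cY_0\cap(Y'\times Y'').
\]
These are open subsets of $Y$, $Y$ and $\cY_0$.

\emph{Step 1: descent to $\cY_0^\circ$.} Form the family \eqref{J} for the inclusion $X\times X\to Y\times Y$. Its part $\cJ_0$ over $t=0$ has two projections
\[
q:\cJ_0\to G\times G,\qquad r:\cJ_0\to\cY_0.
\]
The first is proper, and the second is smooth with irreducible fibers. By Lemma \ref{barth}, the class $\gamma=\mathrm{pr}_1^*\alpha-\mathrm{pr}_2^*\alpha$ on $X\times X$ vanishes on the general $F_g$.

Let $\Psi$ be the unshifted complex of nearby cycles of $\cY\to\mathbb A^1$. By Remark \ref{rem1}, $\mathcal H^0\Psi=\QQ$, and $\mathcal L=\mathcal H^1\Psi$ is constant on each cell. Let $\Omega\subset G\times G$ be the dense open set of pairs $(h_1,h_2)$ such that $X\times X$ is transversal to all the cells $h_1C_u\times h_2C^v$. On $\Omega$ we have an exact sequence of local systems
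\[
q_*r^*\mathcal L\xrightarrow{\ \partial\ }R^2q_*\QQ\longrightarrow R^2q_*r^*\Psi.
\]
Nearby cycles commute with smooth pullback and proper direct image. So the general stalk of the last term is $H^2(F_g)$, for general $g$. Hence the section $\gamma$ of the middle term lies in the image of $\partial$.

The first term has finite monodromy. Indeed, its stalk embeds in a sum of stalks of $\mathcal L$ indexed by the connected components of the sets $(X\times X)\cap(h_1C_u\times h_2C^v)$, and monodromy only permutes the summands. By averaging, $\gamma=\partial\sigma$ for a global section $\sigma$ of $r^*\mathcal L$ on $q^{-1}(\Omega)$.

The set $\Omega$ is stable under right multiplication by $B\times B^-$, so $r(q^{-1}(\Omega))$ is a union of cells. As $X$ is bulky, this union is $\cY_0^\circ$. The map $q^{-1}(\Omega)\to\cY_0^\circ$ is open with connected fibers, so $\sigma$ descends to $\cY_0^\circ$. We obtain a class $\theta=\partial\sigma\in H^2(\cY_0^\circ)$ whose pullback to each fiber of $q$ over $\Omega$ is $\gamma$.

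\emph{Step 2: gluing.} Let $I=\{v\mid c\le\ell(v)\le m\}$, and for $v\in I$ put $Y_v'=Y_v\cap Y'$. Define $\mu_v\in H^2(Y_v')$ by restricting $\theta$ to $Y_v'\times\{y\}$, where $y\in Y^v\cap Y''$. The set $Y^v\cap Y''$ is connected, so $\mu_v$ does not depend on $y$. It follows that $\mu_v$ restricts to $\mu_u$ whenever $u\le v$.

The $Y_v'$ cover $Z'=Z\cap Y'$. The set of $v$ for which $Y_v'$ contains a given point has a least element. So there is a spectral sequence of mixed Hodge structures
\[
E_1^{i,j}=\bigoplus_{v_0<\dots<v_i}H^j(Y'_{v_0})\ \Longrightarrow\ H^{i+j}(Z'),
\]
where the chains are taken in $I$, and $(\mu_v)\in E_2^{0,2}$.

Each $Y_v'$ is normal and contains the dense cell $C_v$, so $H^1(Y_v')=0$ and $d_2(\mu_v)=0$. Schubert varieties have rational singularities, so the fibers of a resolution of $Y_v'$ have no $H^1$. Thus $H^2(Y_v')$ injects into the cohomology of a smooth variety, and it has weights at least two. Since $E_3^{3,0}$ has weight zero, $d_3(\mu_v)=0$. Hence some $\mu\in H^2(Z')$ restricts to all the $\mu_v$.

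\emph{Step 3: extension to $Y$.} The closed set $Y\setminus Y'$ has dimension $c-1$. By \eqref{depth},
\[
H^i_{Y\setminus Y'}(Y,\mathcal N)=0\qquad\text{for } i<(m+1)-(c-1)=e+2.
\]
Also $H^i(Y,\mathcal N)=H^i(Y,Z)=0$ for $i\le2m+1$. Therefore $H^i(Y',Z')=0$ for $i\le e$. As $e\geq3$, the class $\mu$ extends to $Y'$. It extends further to a class $\lambda\in H^2(Y)$, since $Y\setminus Y'$ has codimension at least two.

Finally, let $(h_1,h_2)$ be general and $\ell(w)=m$. Choose $y\in h_2^{-1}X\cap Y^w$. On $(h_1^{-1}X\cap Y_w)\times\{y\}$ the class $\theta$ equals both $\alpha$ and $\lambda$. Lemma \ref{detect}, applied to $h_1^{-1}X$, gives $\alpha=\lambda|_X$.
\end{proof}

\end{document}
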